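\documentclass[11pt]{article}
\usepackage{amsmath,amssymb}

\newtheorem{Theorem}{Theorem}[section]
\newtheorem{Proposition}[Theorem]{Proposition}
\newtheorem{Lemma}[Theorem]{Lemma}
\newtheorem{Corollary}[Theorem]{Corollary}
\newtheorem{Definition}[Theorem]{Definition}
\newenvironment{Proof}{\par\noindent\emph{Proof:}}{\hspace*{\fill}$\Box$\par\medskip}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\F}{\mathcal{F}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\Hac}{\mathcal{H}_{\mathrm{ac}}}
\newcommand{\Hd}{\mathcal{H}_{\mathrm{d}}}
\newcommand{\Pf}{P_{\mathrm{f}}}
\newcommand{\eps}{\varepsilon}
\newcommand{\jp}[1]{\langle #1\rangle}
\newcommand{\ip}[2]{\langle #1,#2\rangle}
\newcommand{\spec}{\operatorname{spec}}
\newcommand{\Ran}{\operatorname{Ran}}
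\newcommand{\im}{\operatorname{Im}}

\begin{document}
\title{\Large\bf Scattering states of the Nelson Hamiltonian with dispersionless bosons -\\
Completeness at all energies and all couplings}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We consider a quantum particle in $d\geq2$ dimensions, coupled through a short range form factor to a
Bose field of constant frequency. The particle is free or moves in a short range potential. We prove
that the wave operators map onto the absolutely continuous subspace, so that the scattering matrix is
unitary. There is no restriction on the coupling strength, the energy, the total momentum or the number
of bosons. For almost every depth of a nowhere vanishing potential well, the singular continuous
spectrum is empty as well.
\end{abstract}

\section{Introduction}

Completeness of scattering states is usually proved in one of two ways. One may follow the wave function
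in time and look for observables that increase along the motion, or one may fix the energy and study the
resolvent near the real axis. For finitely many particles with quadratic kinetic energy the first way has
been very successful. It is much less effective for a particle that travels through a quantized field.
The freely moving objects are then dressed particles, and beyond weak coupling little is known about
their number or their energy-momentum relations. Moreover, collisions may send a dressed particle back
and forth between bosons any number of times.

Here we take the second way. Our model is the Nelson Hamiltonian $H$ for bosons of constant frequency,
also known as the polaron model, with an arbitrary rotation invariant Schwartz form factor. We allow a
short range external potential and write $H_V=H+V$. Betz, Hiroshima, L\H{o}rinczi, Minlos and Spohn
\cite{BHLMS} estimated the particle density and the boson cloud in a ground state of the Nelson
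Hamiltonian, and pointed to scattering theory as a use for their bounds. The question in the background,
stressed in \cite{HS95}, is whether a general state resolves into a dressed particle and free radiation
as $t\to\pm\infty$.

We show that it does. For every $\Psi$ in the absolutely continuous subspace of $H_V$ and every
$\delta>0$, the vector $e^{-itH_V}\Psi$ stays for all large $t$ within $\delta$ of a finite sum of terms
\[
e^{-int}\,a^*(g_1)\cdots a^*(g_n)\,e^{-itH}\psi ,
\]
where $\psi$ is a wave packet of dressed one-particle states. In particular the scattering matrix is
unitary (Theorem \ref{main}). This holds for every coupling strength and includes the translation
invariant case $V=0$. The singular spectrum is carried by a Lebesgue null set of thresholds. For almost
every depth of a nowhere vanishing potential well, eigenvectors and scattering states together span the
whole Hilbert space (Theorem \ref{generic}).

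The proof rests on a bound for solutions of the stationary Schr\"odinger equation with finitely many
localized sources (Theorem \ref{apriori}). It says that such a solution decays rapidly away from the
sources, up to a term controlled by the radiated flux, uniformly in the positions of the sources. We prove
it by induction on the energy. Since the bosons do not move, removing one of them lowers the energy by one
and adds one more source. What remains when there is no distant boson is a dressed particle, and its
amplitude solves an exact scalar Helmholtz equation. Repeated collisions are thereby reduced to a
diffraction estimate for the free Laplacian. No Mourre estimate is used, and nothing is assumed about the
mass shells, which may be embedded in the continuum.

For confined particles and massive bosons, asymptotic completeness is due to Derezi\'nski and G\'erard
\cite{DG99}; see \cite{FGS02} for atoms below the ionization threshold and \cite{DGK15} for the weakly
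coupled massless spin-boson model. Scattering theory for the translation invariant model goes back to
Fr\"ohlich \cite{Fr73}. The bottom of its spectrum is analysed in \cite{Fr74,Sp88,Mo05}, and spectral
results at weak coupling are found in \cite{AMZ05,DS23}. Completeness is known with a cutoff at one boson
\cite{GMR11}, and for Compton scattering at weak coupling and low energy with an infrared cutoff
\cite{FGS04}. Closest to our work is the theorem of Dybalski and M{\o}ller \cite{DM15}, which builds on
the Mourre estimate of \cite{MR13}. It holds at every coupling and covers dispersive bosons too, but only
below the two-boson threshold, where at most one free boson is present. To our knowledge no completeness
result above that threshold was available at arbitrary coupling. That mass shells can be complicated is
seen in Fr\"ohlich's polaron model, where the number of bound states grows without bound with the coupling
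\cite{MS23} and the lowest shell ends at finite momentum \cite{Sc26}.

Our result has limits. For a given potential, and in particular for $V=0$, we do not exclude singular
spectrum inside the null set of thresholds. The method also does not cover dispersive bosons, dimension
one, or the long range form factor $1/|k|$ of Fr\"ohlich's model.

\section{The Hamiltonian and its fibres}

Let $d\geq2$ and let $\F$ be the symmetric Fock space over $L^2(\R^d)$, with vacuum $|0\rangle$, number
operator $N$ and field momentum $\Pf=d\Gamma(-i\nabla)$. One-boson wave functions are written in position
space. Scalar products are antilinear in the first entry, $[a(f),a^*(g)]=\ip fg$, and
$\jp x=(1+x^2)^{1/2}$. On $\cH=L^2(\R^d;\F)$ we put
\begin{equation}
H=-\tfrac12\Delta_x+N+a(\varrho_x)+a^*(\varrho_x),\qquad H_V=H+V(x),
\end{equation}
where $\varrho_x=\varrho(\cdot-x)$. Throughout the paper we assume that
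\begin{itemize}
\item[(i)] $\varrho$ is a real, rotation invariant Schwartz function,
\item[(ii)] $V$ is real and $\jp x^nV\in L^\infty(\R^d)$ for all $n$.
\end{itemize}
Up to the normalization of $\varrho$ this is the operator of \cite{BHLMS} with $\omega\equiv1$. The
coupling constant is part of $\varrho$. Since $V=0$ is allowed, statements about $H_V$ apply to $H$.

The operator $H_V$ is self-adjoint on $D(-\Delta+N)$ and bounded below. We fix $c$ with $H_V+c\geq1$ and
recall three standard facts. First, $(N+1)^sH_V(N+1)^{-s}-H_V$ is bounded for every $s$, and therefore
\begin{equation}\label{higher}
\|N^n(H_V+c)^{-n}\|<\infty\qquad(n\in\N).
\end{equation}
Secondly, if $\Phi\in D(H)$ and $H_V\Phi\in D(N^{1/2})$, then $a(g)\Phi\in D(H)$ and
\begin{equation}\label{pull}
(H_V+1)a(g)\Phi=a(g)H_V\Phi-\ip g{\varrho_x}\Phi .
\end{equation}
This is the pull-through formula. It follows by testing against smooth vectors with finitely many bosons.
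In the same way $(H_V-1)a^*(g)\Phi=a^*(g)H_V\Phi+\ip{\varrho_x}g\Phi$.

The third fact concerns the weights
\begin{equation}\label{theta}
\theta(x)=\jp{(x-x_0)/L}^{-n},\qquad x_0\in\R^d,\quad L\geq1,\quad n\in\R .
\end{equation}
They satisfy $\theta(x)\leq C\jp{x-x'}^{|n|}\theta(x')$ and
$|\nabla\theta|+|\Delta\theta|\leq CL^{-1}\theta$. In this section all constants are independent of $x_0$
and $L$. For $\lambda<\inf\spec H_V$, conjugation with $e^{b\cdot x}$ for small $b$ shows that the
resolvent decays exponentially off the diagonal in $x$. Hence
\begin{equation}\label{CT}
\|\theta A(H_V-\lambda)^{-1}\theta^{-1}\|\leq C,\qquad A=1,\ \nabla_x,\ N^{1/2}.
\end{equation}
Using this at the point $-c$ we get, for all real $\lambda$, $n\geq0$ and $\Phi\in D(H)$,
\begin{align}
\|\theta\nabla\Phi\|+\|\theta N^{1/2}\Phi\|&\leq C\|\theta(H_V-\lambda)\Phi\|+C\|\theta\Phi\|,\label{local}\\
\|(H_V-\lambda)\theta\Phi\|&\leq C\|\theta(H_V-\lambda)\Phi\|+CL^{-1}\|\theta\Phi\|.\label{commH}
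\end{align}

The operator $H$ commutes with the total momentum $P=-i\nabla_x+\Pf$. The unitary map
\[
\hat\Phi(Q)=(2\pi)^{-d/2}\int e^{-ix\cdot(Q-\Pf)}\Phi(x)\,dx
\]
turns $P$ into multiplication by $Q$, and $H$ into the direct integral of the operators
\[
H(Q)=\tfrac12(Q-\Pf)^2+N+a(\varrho)+a^*(\varrho)
\]
in $\F$. These have a common domain and obey (\ref{higher}) uniformly in $Q$. For $O\in SO(d)$ we have
$\Gamma(O)H(Q)\Gamma(O)^{-1}=H(OQ)$.

By a \emph{multiplier} we mean a family $T(Q)$ of bounded operators from $\F$ to some Hilbert space which
is smooth in norm and constant outside a compact set. We write $T(P)\Phi$ for the ordinary inverse Fourier
transform of $Q\mapsto T(Q)\hat\Phi(Q)$. Apart from a term acting pointwise in $x$, this is an integral
operator whose kernel decreases rapidly in $x-x'$. Thus
\begin{equation}\label{commT}
\|\theta T(P)\theta^{-1}\|\leq C,\qquad \|[T(P),\theta]\Phi\|\leq CL^{-1}\|\theta\Phi\| .
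\end{equation}

\section{Dressed particles and critical energies}

Let $\Sigma$ be the set of pairs $(Q,\lambda)$ such that $\lambda$ is an eigenvalue of $H(Q)$, and put
\[
\cE_\lambda=\{(Q,e):\ H(Q)e=\lambda e,\ \|e\|=1\}.
\]
If $(Q_i,\lambda_i)\to(Q,\lambda)$, a weak limit of corresponding eigenvectors lies in the kernel of
$H(Q)-\lambda$. So for $\phi\in\F$ the set where $\|1_{\{\lambda\}}(H(Q))\phi\|\geq\frac12$ is closed, and
$\Sigma$ is a countable union of compact sets. The space of \emph{dressed one-particle states} is
\[
\Hd=\Ran 1_\Sigma(P,H)\cap\Hac(H).
\]
It consists of the $\psi\in\Hac(H)$ for which $\hat\psi(Q)$ lies in the pure point subspace of $H(Q)$ for
almost every $Q$.

We call $\lambda$ \emph{critical} if $\ip e{Q\cdot(Q-\Pf)e}=0$ for some $(Q,e)\in\cE_\lambda$. This means
that some dressed particle of energy $\lambda$ has zero momentum or zero radial velocity. The sets of
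\emph{thresholds} are
\[
\cT=\{\text{critical energies}\}+\N_0,\qquad \cT_V=\cT\cup\big(\{\text{eigenvalues of }H_V\}+\N_0\big).
\]

\begin{Lemma}\label{sard}
$\cT$ and $\cT_V$ have Lebesgue measure zero.
\end{Lemma}

\begin{Proof}
$H(0)$ and $H_V$ have countably many eigenvalues. By rotation invariance it remains to consider triples
$(q,\lambda,e)$ with $q>0$, $((q,0,\dots,0),e)\in\cE_\lambda$ and $\ip e{(q-P_1)e}=0$, where $P_1$ is the
first component of $\Pf$. We may restrict $\lambda$ to a bounded interval, and then $\|(q-P_1)e\|$ is
bounded. Two such triples satisfy
\[
(\lambda'-\lambda)\ip e{e'}=(q'-q)\Big(\ip{(q-P_1)e}{e'-e}+\tfrac12(q'-q)\ip e{e'}\Big).
\]
Hence $|\lambda'-\lambda|\leq C\delta|q'-q|$ whenever $|q'-q|+\|e'-e\|\leq\delta\leq\frac12$.

By separability the triples split into countably many classes of diameter at most $\frac12$ in $(q,e)$. In
one class $q$ ranges over a set $A$, and $\lambda=h(q)$ with a Lipschitz function $h$, which we extend to
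$\R$. For every $\delta$, the set $A$ is a countable union of sets on which $h$ has Lipschitz constant
$C\delta$. Each of these has only countably many isolated points. So $h'=0$ on $A$ outside a null set, and
$h(A)$ is a null set.
\end{Proof}

To count the bosons that do not belong to the cloud of the particle we use coherent states. For
$\alpha=(y,k)\in\R^{2d}$ put
\[
g_\alpha(\xi)=\pi^{-d/4}e^{ik\cdot(\xi-y)-(\xi-y)^2/2},\qquad a_\alpha=a(g_\alpha),\qquad
d\alpha=(2\pi)^{-d}\,dy\,dk .
\]
Then $\int|g_\alpha\rangle\langle g_\alpha|\,d\alpha=1$,
$a_{(y,k)}e^{-ix\cdot\Pf}=e^{-ix\cdot\Pf}a_{(y-x,k)}$, and
\begin{equation}\label{overlap}
|\ip{g_\alpha}{\varrho_x}|\leq C_n\jp{x-y}^{-n}\jp k^{-n}\qquad(n\in\N).
\end{equation}
For a Borel set $I\subset\R^{2d}$ and $R>0$ define $N_I=\int_Ia_\alpha^*a_\alpha\,d\alpha\leq N$ and
\[
\cN^I_R(\Phi)=\int dx\int_{\alpha\in I,\ |(y-x,k)|>R}\|a_\alpha\Phi(x)\|^2\,d\alpha .
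\]
We omit $I$ when $I=\R^{2d}$. These are closed nonnegative forms, so they are weakly lower semicontinuous.
The next lemma says that a state with nearly sharp energy and few distant bosons must contain a dressed
particle.

\begin{Lemma}\label{elliptic}
Let $T$ be a multiplier with $T(Q)e\neq0$ for all $(Q,e)\in\cE_\lambda$. For every $R$ there is $C_R$ such
that
\[
\|\Phi\|^2\leq2\,\cN_R(\Phi)+C_R\|(H-\lambda)\Phi\|^2+C_R\|T(P)\Phi\|^2\qquad(\Phi\in D(H)).
\]
\end{Lemma}

\begin{Proof}
Put $b_R=\int_{|\alpha|>R}|g_\alpha\rangle\langle g_\alpha|\,d\alpha$. Then
$\cN_R(\Phi)=\int\ip{\hat\Phi(Q)}{d\Gamma(b_R)\hat\Phi(Q)}\,dQ$, so it suffices to prove the inequality in
each fibre, uniformly in $Q$. If it fails, there are $Q_i$ and unit vectors $\psi_i$ with
\[
\ip{\psi_i}{d\Gamma(b_R)\psi_i}\leq\tfrac12,\qquad(H(Q_i)-\lambda)\psi_i\to0,\qquad T(Q_i)\psi_i\to0 .
\]
We may assume that $\psi_i$ converges weakly to some $\psi$. The operator $1-b_R$ is compact. Its norm is
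less than one, because $\alpha\mapsto\ip{g_\alpha}f$ is real analytic and hence $b_R$ is injective. Thus
\begin{equation}\label{compact}
\Gamma(1-b_R)\ \text{ is compact, and }\ \Gamma(1-b_R)\geq1-d\Gamma(b_R).
\end{equation}
It follows that $\psi\neq0$. Since $\|(Q_i-\Pf)\psi_i\|$ is bounded, so is $Q_i\ip\phi{\psi_i}$ for
$\phi\in D(\Pf)$. Hence the $Q_i$ are bounded, and we may assume $Q_i\to Q$. But then
$H(Q)\psi=\lambda\psi$ and $T(Q)\psi=0$, a contradiction.
\end{Proof}

\section{Bounds on solutions with localized sources}

For a vector valued function $\Phi$ and a nonnegative function $\mu$ on $\R^d$ we write
\[
[\Phi](z)=\int_{|x-z|\leq1}\|\Phi(x)\|^2\,dx,\qquad
M(\mu)=\sup_{z\in\R^d,\ r\geq1}\frac1r\int_{B(z,r)}\mu .
\]
The functional $M$ is subadditive, $M(\mu)\leq\|\mu\|_1$ and $M(h*\mu)\leq\|h\|_1M(\mu)$. For the weights
(\ref{theta}) with $n\geq1$ we have $\int\theta^2\mu\leq CL\,M(\mu)$.

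\begin{Definition}\label{regular}
Let $K$ be $H_V$, or $-\Delta$ in $L^2(\R^d)$. A real number $\lambda$ is \emph{regular} for $K$ if for
all $m,n\in\N$ there are $n'$ and $C$ with the following property. Whenever $\Phi\in D(K)$,
$y_1,\dots,y_m\in\R^d$, $0<\eps\leq1$ and
\begin{equation}\label{source}
(K-\lambda)\Phi=S_1+\dots+S_m+\eta ,
\end{equation}
there is a function $\mu\geq0$ such that
\begin{equation}\label{bound}
[\Phi](z)\leq C\sum_{j=1}^m\jp{z-y_j}^{-2n}s_j^2+\mu(z),\qquad M(\mu)\leq CF^2 .
\end{equation}
Here $s_j=\|\jp{x-y_j}^{n'}S_j\|$ and $F^2=\eps\|\Phi\|^2+\eps^{-1}\|\eta\|^2$.
\end{Definition}

We may always increase $n'$, and we always take the smallest possible $\mu$, which does not depend on
$\eps$. The number $F^2$ measures the flux. For instance $\Phi=(K-\lambda-i\eps)^{-1}S$ solves
(\ref{source}) with $\eta=i\eps\Phi$, and then $F^2=2\im\ip S\Phi$.

By (\ref{CT}), every $\lambda<\inf\spec H_V$ is regular for $H_V$. The following statement is the only
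place where $d\geq2$ matters. Its proof does not involve the field and is given in the Appendix.

\begin{Proposition}\label{helmholtz}
Every $\kappa^2>0$ is regular for $-\Delta$.
\end{Proposition}

We now draw two consequences at energy $\lambda$ from the regularity of $\lambda-1$.

\begin{Lemma}\label{far}
Let $\lambda-1$ be regular for $H_V$, and let $m,n\in\N$. There are $n'$, $C$ and a function $\delta(R)$
tending to zero as $R\to\infty$ with the following property. If (\ref{source}) holds for $K=H_V$ with
$S_j,\eta\in D(N^{1/2})$, and if $I\subset\R^{2d}$ and $0<\eps\leq1$, then there is $\mu\geq0$ with
\[
M(\mu)\leq C\big(\eps\|N_I^{1/2}\Phi\|^2+\eps^{-1}\|N_I^{1/2}\eta\|^2\big)
\]
such that, for all $R$ and all weights (\ref{theta}) with exponent $n$,
\[
\cN_R^I(\theta\Phi)\leq\delta(R)\|\theta\Phi\|^2
+C\sum_j\theta(y_j)^2\|\jp{x-y_j}^{n'}N^{1/2}S_j\|^2+C\int\theta^2\mu .
\]
The constants depend only on $m,n,d,\varrho$ and on the constants of Definition \ref{regular} for
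$\lambda-1$ and the pair $(m+1,n+d)$.
\end{Lemma}

\begin{Proof}
By (\ref{pull}),
\[
(H_V-\lambda+1)a_\alpha\Phi=\sum_ja_\alpha S_j-\ip{g_\alpha}{\varrho_x}\Phi+a_\alpha\eta .
\]
We regard the middle term as a further source, centred at the position $y$ of the boson $\alpha=(y,k)$.
With $n_1=n+d$, regularity of $\lambda-1$ and (\ref{overlap}) give
\begin{align*}
[a_\alpha\Phi](z)\leq{}&C\sum_j\jp{z-y_j}^{-2n_1}\|\jp{x-y_j}^{n'}a_\alpha S_j\|^2\\
&+C\jp{z-y}^{-2n_1}\jp k^{-2d}\|\jp{x-y}^{-n_1}\Phi\|^2+\mu_\alpha(z),
\end{align*}
where $M(\mu_\alpha)\leq C(\eps\|a_\alpha\Phi\|^2+\eps^{-1}\|a_\alpha\eta\|^2)$. Multiply by $\theta(z)^2$
and integrate over all $z$ and $\alpha\in I$ with $|(y-z,k)|>R-1$. The left hand side then dominates a
fixed multiple of $\cN_R^I(\theta\Phi)$. On the right hand side, the first term gives the stated sum,
because $\int\theta(z)^2\jp{z-y_j}^{-2n_1}dz\leq C\theta(y_j)^2$. The last term gives $\int\theta^2\mu$
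with $\mu=\int_I\mu_\alpha\,d\alpha$. In the middle term we use
$\theta(z)\leq C\jp{z-y}^n\jp{y-x}^n\theta(x)$ and obtain $\delta(R)\|\theta\Phi\|^2$, with
\[
\delta(R)=C\int_{|(y,k)|>R-1}\jp y^{-2d}\jp k^{-2d}\,dy\,dk .
\]
\end{Proof}

The second consequence is that the boson cloud of a dressed particle is localized in position and
momentum, even if its energy is embedded in the continuum. Let $W=\frac12(\xi^2-\Delta_\xi+d)$ on
$L^2(\R^d)$, and $\F_\infty=\bigcap_nD(d\Gamma(W)^n)$.

\begin{Lemma}\label{cloud}
Let $\lambda-1$ be regular for $H$. Then $\cE_\lambda$ is a compact subset of $\R^d\times\F$, and
$e\in\F_\infty$ for all $(Q,e)\in\cE_\lambda$.
\end{Lemma}

\begin{Proof}
Put $\Psi(x)=e^{ix\cdot(Q-\Pf)}e$. This function has norm one at every $x$ and solves
$(H-\lambda)\Psi=0$ locally. Since $\|a_{(y,k)}\Psi(x)\|=\|a_{(y-x,k)}e\|$, we have $a_\alpha\Psi\in\cH$
for almost every $\alpha$. Testing against compactly supported vectors as in (\ref{pull}) gives
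$a_\alpha\Psi\in D(H)$ and
\[
(H-\lambda+1)a_\alpha\Psi=-\ip{g_\alpha}{\varrho_x}\Psi .
\]
Apply (\ref{bound}) with $m=1$, $\eta=0$ and $\eps\to0$. Then $\mu=0$, and so
$[a_\alpha\Psi](0)\leq C_n\jp\alpha^{-n}$ for all $n$. Hence
$\int|\alpha|^{2n}\|a_\alpha e\|^2d\alpha\leq C_n$ uniformly on $\cE_\lambda$. Now
\[
\int(\alpha^2/2)^n|g_\alpha\rangle\langle g_\alpha|\,d\alpha=W(W+1)\cdots(W+n-1)\geq W^n,
\]
and $d\Gamma(W)^n\leq N^{2n}+d\Gamma(W^{2n})$ by Jensen's inequality. Together with (\ref{higher}), this
bounds $\|d\Gamma(W)^ne\|$ uniformly on $\cE_\lambda$ for every $n$.

The operator $d\Gamma(W)$ has compact resolvent. The components of $\Pf$ shift its eigenvalues by $\pm1$
and are bounded by a power of it. So the vectors $e$ lie in a compact set, and
$|Q|\leq\|(Q-\Pf)e\|+\|\Pf e\|$ is bounded. Finally, $\cE_\lambda$ is closed.
\end{Proof}

We have just seen that $\Pf$ maps $\F_\infty$ into itself. The generators of the rotations commute with
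$d\Gamma(W)$ and are bounded by it, so $O\mapsto\Gamma(O)\psi$ is smooth for $\psi\in\F_\infty$.

In proving regularity for $H_V$ we may replace $s_j$ and $F$ in (\ref{bound}) by
\[
\tilde s_j=\|\jp{x-y_j}^{n'}(N+1)^{1/2}S_j\|,\qquad
\tilde F^2=\eps\|(N+1)^{1/2}\Phi\|^2+\eps^{-1}\|(N+1)^{1/2}\eta\|^2 .
\]
To see this, apply $(\lambda+c)(H_V+c)^{-1}$ to (\ref{source}). By (\ref{CT}) the new data satisfy
$\tilde s_j\leq Cs_j$ and $\tilde F\leq CF$. The new solution differs from $\Phi$ by
$(H_V+c)^{-1}(\sum_jS_j+\eta)$, and this difference obeys (\ref{bound}) by (\ref{CT}) and $\|\eta\|\leq F$.

\begin{Theorem}\label{apriori}
Every $\lambda\notin\cT$ is regular for $H$.
\end{Theorem}

\begin{Proof}
Energies below the spectrum are regular. By induction it suffices to treat a non-critical $\lambda$ for
which $\lambda-1$ is regular.

We first derive the Helmholtz equation for a dressed particle. Let $(Q_0,e_0)\in\cE_\lambda$. Then
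$\kappa=|Q_0|>0$. For $Q$ near $Q_0$ choose rotations $O(Q)$, smooth in $Q$, with $O(Q_0)=1$ and
$O(Q)Q_0=\kappa Q/|Q|$. Let $\chi$ be smooth and supported near $Q_0$, with $\chi(Q_0)=1$. The vector
$e(Q)=\chi(Q)\Gamma(O(Q))e_0$ lies in the kernel of $H(\kappa Q/|Q|)-\lambda$, and
\[
H(Q)-H(\kappa Q/|Q|)=\tfrac12(Q^2-\kappa^2)-(|Q|-\kappa)\,Q\cdot\Pf/|Q| .
\]
Therefore
\begin{equation}\label{factor}
(H(Q)-\lambda)e(Q)=(Q^2-\kappa^2)\,\ell(Q),\quad
\ell(Q)=\chi(Q)\Gamma(O(Q))\Big(\frac12-\frac{Q_0\cdot\Pf}{\kappa(|Q|+\kappa)}\Big)e_0 .
\end{equation}
By Lemma \ref{cloud}, both $e(\cdot)$ and $\ell(\cdot)$ belong to $C_c^\infty(\R^d;\F)$. As $\lambda$ is
not critical,
\[
\ip{\ell(Q_0)}{e_0}=(2\kappa^2)^{-1}\ip{e_0}{Q_0\cdot(Q_0-\Pf)e_0}\neq0 .
\]
Since $\cE_\lambda$ is compact, there are finitely many such triples $(\kappa_i,e_i,\ell_i)$ for which the
multiplier $T(Q)\psi=(\ip{\ell_i(Q)}\psi)_i$ satisfies the hypothesis of Lemma \ref{elliptic}.

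Now let $\Phi$ solve (\ref{source}), and let $u_i$ be the components of $T(P)\Phi$. With the multipliers
$T_i(Q)\psi=\ip{e_i(Q)}\psi$, equation (\ref{factor}) gives
\[
(-\Delta-\kappa_i^2)u_i=\sum_jT_i(P)S_j+T_i(P)\eta .
\]
Fix $n>d$ and let $\theta$ be as in (\ref{theta}). Proposition \ref{helmholtz}, used with exponent $n+d$,
and (\ref{commT}) show that
\[
\|\theta T(P)\Phi\|^2\leq C\sum_j\theta(y_j)^2s_j^2+C\int\theta^2\mu,\qquad M(\mu)\leq CF^2 .
\]
A bound of the same form holds for $\|\theta(H-\lambda)\Phi\|^2$, with $\mu(x)=\|\eta(x)\|^2$.

Apply Lemma \ref{elliptic} to $\theta\Phi$. We estimate its three terms by Lemma \ref{far}, by
(\ref{commH}) and by (\ref{commT}), respectively. For sufficiently large $n'$ the result is
\[
\|\theta\Phi\|^2\leq\big(2\delta(R)+C_RL^{-2}\big)\|\theta\Phi\|^2
+C_R\sum_j\theta(y_j)^2\tilde s_j^2+C_R\int\theta^2\mu ,
\]
where $M(\mu)\leq C\tilde F^2$ and $\mu$ does not depend on $x_0$. Choose first $R$ and then $L$ so that
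the bracket is at most $\frac12$. Then, for every $x_0$,
\[
[\Phi](x_0)\leq C\|\theta\Phi\|^2\leq C\sum_j\jp{x_0-y_j}^{-2n}\tilde s_j^2
+C\big(\jp\cdot^{-2n}*\mu\big)(x_0).
\]
This is (\ref{bound}).
\end{Proof}

The external potential can be treated as one more source.

\begin{Theorem}\label{aprioriV}
Every $\lambda\notin\cT_V$ is regular for $H_V$.
\end{Theorem}

\begin{Proof}
By Theorem \ref{apriori} and induction we may assume that $\lambda$ is regular for $H$, that $\lambda-1$
is regular for $H_V$, and that $\lambda$ is not an eigenvalue of $H_V$. Fix $m$ and $n>d$, take $n'$ large
and let $\theta=\jp x^{-n}$. If $\Phi$ solves (\ref{source}) for $H_V$, it solves the same equation for
$H$ with the additional source $-V\Phi$ centred at $0$. Thus
\begin{equation}\label{extra}
[\Phi](z)\leq C\jp z^{-2n-2d}\|\theta\Phi\|^2+C\sum_j\jp{z-y_j}^{-2n-2d}s_j^2+\mu(z)
\end{equation}
with $M(\mu)\leq CF^2$. Put $\beta^2=\sum_j\theta(y_j)^2\tilde s_j^2+\tilde F^2$. Since
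$\jp{z-y_j}\leq2\jp z\jp{y_j}$, it suffices to show that $\|\theta\Phi\|\leq C\beta$.

Suppose instead that there are solutions $\Phi_i$ with $\|\theta\Phi_i\|=1$ and $\beta_i\to0$. We may
assume that $\theta\Phi_i$ converges weakly to some $\theta\Phi$. Since
$\|\theta(H_V-\lambda)\Phi_i\|\leq C\beta_i$, the limit solves $(H_V-\lambda)\Phi=0$ weakly. The integral
of the last two terms of (\ref{extra}) against $\theta^2$ is at most $C\beta_i^2$. Hence $\Phi\in\cH$, and
so $\Phi=0$. For the same reason $\limsup_i\|1_{\{|x|>r\}}\theta\Phi_i\|^2\leq\frac14$ for large $r$. By
Lemma \ref{far}, $\limsup_i\cN_R(\theta\Phi_i)\leq\frac14$ for large $R$. Now (\ref{compact}) gives
\[
\liminf_i\ip{\theta\Phi_i}{X\theta\Phi_i}\geq\tfrac12,\qquad
X=1_{\{|x|\leq r\}}\,e^{-ix\cdot\Pf}\Gamma(1-b_R)e^{ix\cdot\Pf}.
\]
On $|x|\leq r$ the operator $X$ is multiplication by a norm continuous function with compact values, so
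$X(1-\Delta)^{-1/2}$ is compact. By (\ref{local}), $\nabla(\theta\Phi_i)$ is bounded. Hence $\Phi\neq0$, a
contradiction.
\end{Proof}

For $p\in\N$ let $G_p$ be the set of $\lambda\in[-p,p]$ at which the property of Definition \ref{regular}
holds for both $H$ and $H_V$, with $m=2$, $n=2d+1$ and $n'=C=p$. A change of $\lambda$ can be absorbed
into $\eta$ and changes $F$ continuously, so $G_p$ is compact. These sets increase with $p$, and their
union contains $\R\setminus\cT_V$.

\begin{Corollary}\label{smooth}
Let $K=H$ or $K=H_V$. Then
\begin{align}
\eps\|\jp x^{-1}(K-\lambda\pm i\eps)^{-1}\|^2&\leq C_p&&(\lambda\in G_p,\ 0<\eps\leq1),\label{kato1}\\
\int\|\jp x^{-1}e^{-itK}1_{G_p}(K)\Psi\|^2\,dt&\leq C_p\|\Psi\|^2&&(\Psi\in\cH).\label{kato2}
\end{align}
The singular spectrum of $K$ is carried by $\cT_V$. For $\Psi\in\Hac(K)$ we have
$\jp x^{-1}e^{-itK}\Psi\to0$ as $|t|\to\infty$.
\end{Corollary}

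\begin{Proof}
Use (\ref{bound}) for $\Phi=(K-\lambda\pm i\eps)^{-1}f$, with $S_j=0$ and $\eta=(K-\lambda)\Phi$. Then
$F^2\leq2\eps^{-1}\|f\|^2$, which gives (\ref{kato1}). By Kato's theory of smooth operators
\cite[Theorems XIII.30 and XIII.23]{RS78}, (\ref{kato1}) implies (\ref{kato2}) and
$\Ran1_{G_p}(K)\subset\Hac(K)$. The integrand in (\ref{kato2}) is uniformly continuous, so it tends to
zero. By Lemma \ref{sard} the ranges of the $1_{G_p}(K)$ span a dense subspace of $\Hac(K)$.
\end{Proof}

\section{Asymptotic fields and their vacua}

From now on we consider $t\to+\infty$. The case $t\to-\infty$ is the same, with the sign of $i\eps$
reversed. Let $\cD$ be the set of vectors in $\Hac(H)$ with bounded spectral support.

\begin{Proposition}\label{limits}
For $g\in L^2(\R^d)$ and $\Psi\in\cD$ the limits
\[
a_+(g)\Psi=\lim_{t\to\infty}e^{it(H+1)}a(g)e^{-itH}\Psi,\qquad
a^*_+(g)\Psi=\lim_{t\to\infty}e^{it(H-1)}a^*(g)e^{-itH}\Psi
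\]
exist in norm. The strong limit $U_+$ of $e^{itH_V}e^{-itH}$ exists on $\Hac(H)$ and maps this space
unitarily onto $\Hac(H_V)$.
\end{Proposition}

This follows from Corollary \ref{smooth}. Some care is needed because the sets $G_p$ may have empty
interior, and we give the argument in the Appendix.

By construction $a_+(g)$ lowers and $a_+^*(g)$ raises the energy by exactly one. So both leave $\cD$
invariant. On $\cD$ they are adjoint to each other, and they inherit the canonical commutation relations.
We call $\Psi\in\cD$ a \emph{vacuum} if $a_+(g)\Psi=0$ for all $g$. Space translations only translate $g$.
Hence the vacua with energy below a given bound form a closed subspace which is invariant under all
bounded functions of $P$ and $H$.

\begin{Lemma}\label{easy}
Every $\Psi\in\Hd\cap\cD$ is a vacuum.
\end{Lemma}

\begin{Proof}
Put $\Psi'_t(x)=e^{ix\cdot\Pf}(e^{-itH}\Psi)(x)$. Let $\Pi_i\to1$ be projections of finite rank in $\F$
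that commute with $N$. For almost every $Q$ the orbit of $\hat\Psi(Q)$ under $e^{-itH(Q)}$ is precompact.
By dominated convergence, $\sup_t\|(1-\Pi_i)\Psi_t'\|\to0$. By (\ref{higher}) this remains true with a
factor $(N+1)^{1/2}$ inserted. For fixed $i$, the norm of $a(g(\cdot+x))\Pi_i$ is bounded and tends to
zero as $|x|\to\infty$. Corollary \ref{smooth} now gives $a(g)e^{-itH}\Psi\to0$.
\end{Proof}

The converse is the essential step towards completeness.

\begin{Theorem}\label{vacua}
Every vacuum belongs to $\Hd$.
\end{Theorem}

\begin{Proof}
Let $D\subset\R^d$ be a closed ball and $G\subset G_p\cap(G_p+1)$ a compact set, such that $D\times G$
does not meet $\Sigma$. We will show that
\begin{equation}\label{emit}
\|\Psi\|^2\leq C\int\|a_+(g_\alpha)\Psi\|^2\,d\alpha\qquad\text{for }\Psi\in\Ran1_D(P)1_G(H).
\end{equation}
By Fatou's lemma and (\ref{higher}), the right hand side is a bounded form on this space. So it suffices
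to take $\Psi=1_G(H)f$, where $\hat f$ is smooth, has compact support in the interior of $D$ and contains
a bounded number of bosons. The constant in (\ref{emit}) must not depend on $f$.

\emph{Step 1: The outgoing solution.} For $\lambda\in G$ put $u_\eps=(H-\lambda-i\eps)^{-1}f$, where
$\eps$ runs through $1,\frac12,\frac13,\dots$ This solves (\ref{source}) with $S_1=f$, $y_1=0$ and
$\eta=i\eps u_\eps$. By (\ref{kato1}), $\eps\|u_\eps\|^2\leq C_f$, and then (\ref{bound}) gives
$M([u_\eps])\leq C_f$. In particular $\jp x^{-1}u_\eps$ is bounded, and for $\theta=\jp{x/L}^{-d-1}$
\begin{equation}\label{growth}
\|\theta u_\eps\|^2\leq C_fL .
\end{equation}
Borel transforms of finite measures have boundary values almost everywhere. Using a countable dense set of
test vectors, we see that for almost every $\lambda\in G$ the vectors $\jp x^{-1}u_\eps$ converge weakly
to some $\jp x^{-1}u$. We have $(H-\lambda)u=f$ and
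\begin{equation}\label{stone}
\int_G\im\ip fu\,d\lambda=\pi\|\Psi\|^2 .
\end{equation}

\emph{Step 2: The flux of bosons.} Let $I$ run through the centred balls of integer radius in $\R^{2d}$,
and put
\[
\gamma_I(\lambda)=\liminf_{\eps\to0}\eps\|N_I^{1/2}u_\eps\|^2,\qquad\gamma=\sup_I\gamma_I .
\]
As $G$ is closed, the spectral theorem and dominated convergence give
\[
\eps\int_G\|(H+c)^{1/2}(H-\lambda-i\eps)^{-1}(f-\Psi)\|^2\,d\lambda\to0,
\]
where $c$ is such that $H+c\geq1$. So we may replace $f$ by $\Psi$ when integrating over $G$. By Fatou's
lemma and Plancherel's theorem,
\[
\int_G\gamma_I\,d\lambda\leq\lim_{\eps\to0}2\pi\eps\int_0^\infty e^{-2\eps t}
\|N_I^{1/2}e^{-itH}\Psi\|^2\,dt=\pi\int_I\|a_+(g_\alpha)\Psi\|^2\,d\alpha .
\]
The last equality holds because $I$ has finite measure. By monotone convergence,
\begin{equation}\label{gamma}
\int_G\gamma\,d\lambda\leq\pi\int\|a_+(g_\alpha)\Psi\|^2\,d\alpha .
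\end{equation}

\emph{Step 3: Comparison with the flux of the particle.} Fix $\lambda$ as in Step 1. Below, $O(1)$ denotes
a quantity that is bounded in $L$ and $\eps$ for fixed $R$, $f$ and $\lambda$. Since $\lambda-1\in G_p$,
the proof of Lemma \ref{far} applies with $m=1$ and $n=d+1$. Together with (\ref{growth}) it gives
\[
\cN_R^I(\theta u_\eps)\leq C_f\,\delta(R)L+C_1L\,\eps\|N_I^{1/2}u_\eps\|^2+O(1),
\]
where $C_1$ does not depend on $f$, $\lambda$ or $R$, and no constant depends on $I$. Let first
$\eps\to0$ and then $I\uparrow\R^{2d}$. This yields
\[
\cN_R(\theta u)\leq C_f\,\delta(R)L+C_1L\,\gamma(\lambda)+O(1).
\]
Choose a smooth function $\zeta$ with support in $D$ which equals one on the support of $\hat f$. The
multiplier $T=1-\zeta$ is admissible in Lemma \ref{elliptic}, and $T(P)u_\eps=0$. By (\ref{commH}),
(\ref{commT}) and (\ref{growth}), both $(H-\lambda)\theta u_\eps$ and $T(P)\theta u_\eps$ have norm
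$O(1)$. These bounds pass to the weak limit, so $\theta u\in D(H)$, and Lemma \ref{elliptic} gives
\[
\|\theta u\|^2\leq2C_f\,\delta(R)L+2C_1L\,\gamma(\lambda)+O(1).
\]
On the other hand, $\ip{\theta u}{(H-\lambda)\theta u}$ is real. Therefore
\[
|\im\ip{\theta u}{\theta f}|=\big|\im\ip{\theta u}{\theta^{-1}\nabla\theta\cdot\nabla(\theta u)}\big|
\leq C_2L^{-1}\big(\|\theta u\|^2+O(1)\big),
\]
with $C_2$ independent of $f$, $\lambda$ and $R$. Letting $L\to\infty$ and then $R\to\infty$, we find
$\im\ip fu\leq2C_1C_2\,\gamma(\lambda)$. With (\ref{stone}) and (\ref{gamma}) this proves (\ref{emit}).

\emph{Step 4: Conclusion.} Let $\Psi$ be a vacuum. By (\ref{emit}), $1_D(P)1_G(H)\Psi=0$ for all $D$ and
$G$ as above. The set $A_D$ of all $\lambda$ with $(Q,\lambda)\in\Sigma$ for some $Q\in D$ is a Borel set.
Up to a null set, its complement is a countable union of admissible sets $G$. Since $\Psi\in\Hac(H)$, it
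follows that $1_D(P)1_{\R\setminus A_D}(H)\Psi=0$. If $(Q,\lambda)\notin\Sigma$ and $\lambda\notin\cT$,
then $\cE_\lambda$ is compact. So there is a ball $D\ni Q$ with rational centre and radius such that
$\lambda\notin A_D$. Hence $\Psi=1_\Sigma(P,H)\Psi$.
\end{Proof}

\section{Completeness of the scattering states}

We can now prove the results announced in the introduction.

\begin{Theorem}\label{main}
Let $d\geq2$, and let $\varrho$ and $V$ satisfy (i) and (ii). For $\psi\in\Hd$ of bounded energy and
$g_1,\dots,g_n\in L^2(\R^d)$ the limits
\[
\Omega_\pm\big(\psi\otimes a^*(g_1)\cdots a^*(g_n)|0\rangle\big)
=\lim_{t\to\pm\infty}e^{itH_V}e^{-int}a^*(g_1)\cdots a^*(g_n)e^{-itH}\psi
\]
exist. They define isometries $\Omega_\pm:\Hd\otimes\F\to\cH$ which intertwine $H\otimes1+1\otimes N$ with
$H_V$, and
\[
\Ran\Omega_+=\Ran\Omega_-=\Hac(H_V).
\]
In particular the scattering matrix $\Omega_+^*\Omega_-$ is unitary. Every state whose spectral measure
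does not charge the null set $\cT_V$ is a scattering state.
\end{Theorem}

\begin{Proof}
First let $V=0$. We claim that the limit equals $a_+^*(g_1)\cdots a_+^*(g_n)\psi$. If this is known for
$n-1$ factors, then
\[
e^{-i(n-1)t}a^*(g_2)\cdots a^*(g_n)e^{-itH}\psi-e^{-itH}a_+^*(g_2)\cdots a_+^*(g_n)\psi\to0 .
\]
By (\ref{higher}) this difference is bounded in the graph norm of $N$. So it still tends to zero after
applying $a^*(g_1)$, and the claim follows from Proposition \ref{limits}. By Lemma \ref{easy} and the
commutation relations, $\Omega_+$ is an isometry into $\Hac(H)$. It intertwines as stated, because
$a_+^*(g)$ raises the energy by one.

Let $\mathcal M$ be the orthogonal complement of $\Ran\Omega_+$ in $\Hac(H)$. It reduces $H$, and $a_+(g)$
maps $\mathcal M\cap\cD$ into itself. Suppose that $\mathcal M\neq\{0\}$, and let $E$ be the bottom of the
spectrum of $H$ on $\mathcal M$. Choose a nonzero $\Psi\in\mathcal M$ with spectral support in
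$[E,E+\frac12]$. Then $a_+(g)\Psi$ has spectral support below $E$ and so vanishes. By Theorem \ref{vacua},
$\Psi\in\Hd\subset\Ran\Omega_+$, which is absurd.

For general $V$ the limit is obtained by composing with $U_+$. The last assertion follows from Corollary
\ref{smooth}.
\end{Proof}

The passage from the vacua to the range of $\Omega_+$ is the usual one for massive fields, see
\cite{DG99}. Theorem \ref{main} is completeness in the sense of Kato. It leaves open whether $\cT_V$
carries singular continuous spectrum. Below the two-boson threshold such spectrum is excluded for the
fibres $H(Q)$ in \cite{MR13}. At all energies we can exclude it for almost every depth of a potential
well, because $\cT$ does not depend on the potential.

\begin{Theorem}\label{generic}
Let $V_0$ and $V_1$ satisfy (ii), let $V_0>0$ almost everywhere, and put $V=V_1+vV_0$. For almost every
$v\in\R$ the operator $H_V$ has no singular continuous spectrum, and
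\[
\cH=\cH_{\mathrm{pp}}(H_V)\oplus\Ran\Omega_\pm .
\]
\end{Theorem}

\begin{Proof}
We use spectral averaging, cf.\ \cite{CH94}. Let $B=V_0^{1/2}$ and $\im z>0$. The function
$A(v)=B(H_{V_1}+vV_0-z)^{-1}B$ is bounded and holomorphic for $\im v\leq0$. Hence
\[
\int A(v)\frac{dv}{\pi(1+v^2)}=A(-i).
\]
If $(H_{V_1}-iV_0-z)\psi=B\phi$, then $\|B\psi\|^2\leq|\ip{B\psi}\phi|$. So $\|A(-i)\|\leq1$ for all such
$z$. Thus the average over $v$ of the spectral measures of $B\phi$ has a bounded Borel transform, and it
is absolutely continuous.

Let $\cT'\supset\cT$ be a Borel null set. Since $B$ has dense range and $\cH$ is separable,
$1_{\cT'}(H_V)=0$ for almost every $v$. For such $v$ the singular spectrum is carried by
$\cT_V\setminus\cT$, which is countable.
\end{Proof}

\section{Appendix}

\subsection{Proof of Proposition \ref{helmholtz}}

We argue by duality. The test function is a solution of the Helmholtz equation which is made very small
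near each strong source. This is possible because waves of low angular momentum about distant centres are
almost orthogonal, a fact also used for far field splitting \cite{GHS14}. A related mechanism prevents
trapping between several poles in \cite{Du06}. We write $\|w\|_*^2=M(|w|^2)$. Constants depend only on
$d,\kappa,m$ and $n$.

\emph{Step 1: Two bounds of Agmon and H\"ormander} \cite{AH76}. For $b\in L^2(S^{d-1})$ put
$Eb(x)=\int e^{i\kappa\omega\cdot x}b(\omega)\,d\omega$. Then
\begin{equation}\label{AH1}
\|Eb\|_*\leq C\|b\| .
\end{equation}
If $\phi\in L^2$ is supported in a ball of radius $r\geq1$, there is $w_0\in H^2_{\mathrm{loc}}$ with
\begin{equation}\label{AH2}
(-\Delta-\kappa^2)w_0=\phi,\qquad\|w_0\|_*\leq Cr^{1/2}\|\phi\| .
\end{equation}
As our balls have arbitrary centres, we recall the proofs. Use a smooth partition of unity in Fourier
space. Away from the sphere $|Q|=\kappa$ one divides by the symbol. Each of the other pieces has compact
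support in $|Q'|\leq\kappa/2$, in suitable coordinates $x=(x_1,x')$. For such a piece, Plancherel's
theorem in $x'$ bounds $Eb$ in $L^\infty(dx_1;L^2(dx'))$, and this norm dominates $\|\cdot\|_*$. The
corresponding piece of $\phi$ has norm at most $Cr^{1/2}\|\phi\|$ in $L^1(dx_1;L^2(dx'))$. We solve the
equation in $x_1$ with the bounded kernel $ie^{i\tau|x_1|}/2\tau$, where $\tau=(\kappa^2-|Q'|^2)^{1/2}$.

\emph{Step 2: Spherical waves.} A solution of $(-\Delta-\kappa^2)w=0$ in a ball with centre $p$ has there
an expansion $w=\sum_lE(e^{-i\kappa\omega\cdot p}b_l)$, with spherical harmonics $b_l$ of degree $l$. The
terms are orthogonal on concentric balls, and with $\nu=l+d/2-1$
\begin{equation}\label{bessel}
\int_{B(p,t)}|E(e^{-i\kappa\omega\cdot p}b_l)|^2
=(2\pi/\kappa)^d\,\|b_l\|^2\,j_\nu(\kappa t),\qquad j_\nu(X)=\int_0^XJ_\nu(s)^2s\,ds .
\end{equation}
For $s^2\leq\nu+1$ the power series shows that $J_\nu(s)$ lies between $\frac34$ and $1$ times
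$(s/2)^\nu/\Gamma(\nu+1)$. For $s\geq(\nu+1)^2$ one has, uniformly in $\nu\geq0$,
\[
(\pi s/2)^{1/2}J_\nu(s)=\cos(s-\nu\pi/2-\pi/4)+O\big((\nu+1)^2/s\big),
\]
as follows from the Volterra form of Bessel's equation. Consequently
\begin{align}
j_\nu(X)&\leq2^{-2\nu}j_\nu(2X)&&\text{if }\ 4X^2\leq\nu+1,\label{small}\\
j_\nu(X)&\geq X/C&&\text{if }\ X\geq C(\nu+1)^2.\label{large}
\end{align}

\emph{Step 3: Making a solution small near given points.} Put $A=4d+2$. We claim that there is $t_*\geq2$
with the following property. Consider at most $m$ balls $B(p_i,t_i)$ with
\begin{equation}\label{sep}
t_i\geq t_*,\qquad|p_i-p_j|\geq\max(t_i,t_j)^A\quad(i\neq j).
\end{equation}
If $w_0$ solves the homogeneous equation in each $B(p_i,t_i^5)$, then there is $b$ such that $w=w_0-Eb$
satisfies
\begin{equation}\label{cloak}
\|w\|_*\leq C\|w_0\|_*,\qquad\|w\|_{L^2(B(p_i,t_i))}\leq C2^{-t_i}\|w_0\|_* .
\end{equation}

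Let $L_i=\lceil(2\kappa t_i)^2\rceil$. Let $\Pi_i$ be the orthogonal projection onto
$e^{-i\kappa\omega\cdot p_i}$ times the span of the harmonics of degree at most $L_i$. In the expansion of
$w_0$ about $p_i$, the terms with $l\leq L_i$ add up to $E\beta_i$ with $\beta_i\in\Ran\Pi_i$. For these
terms $(\nu+1)^2\leq Ct_i^4$. So for large $t_*$, (\ref{bessel}) and (\ref{large}) with $t=t_i^5$ give
$\|\beta_i\|\leq C\|w_0\|_*$.

Van der Corput's lemma in the polar angle yields
\[
\Big|\int e^{i\kappa\omega\cdot p}h(\omega)\,d\omega\Big|\leq C|p|^{-1/2}\|h\|_{C^1}.
\]
A product of two $L^2$-normalized polynomials of degree at most $L$ on the sphere has $C^1$ norm at most
$CL^d$. Hence, for $i\neq j$ and large $t_*$,
\[
\|\Pi_i\Pi_j\|\leq C\max(t_i,t_j)^{2d-A/2}\leq C/t_*\leq1/(2m).
\]
The matrix $(\Pi_i\Pi_j)$ on $\bigoplus_j\Ran\Pi_j$ therefore has an inverse of norm at most $2$. So there
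is $b$ with $\Pi_ib=\beta_i$ for all $i$ and $\|b\|\leq C\|w_0\|_*$. The first bound in (\ref{cloak})
follows from (\ref{AH1}). The expansion of $w$ about $p_i$ contains only terms with $l>L_i$. By
(\ref{small}),
\[
\|w\|_{L^2(B(p_i,t_i))}\leq2^{-L_i}\|w\|_{L^2(B(p_i,2t_i))}\leq C2^{-L_i}t_i^{1/2}\|w\|_* ,
\]
which gives the second bound.

\emph{Step 4: A bound away from the sources.} Let $(-\Delta-\kappa^2)u=\sum_jS_j+\eta$, and define $s_j$
and $F$ as in Definition \ref{regular}, with $n'=1+5n(A+1)^m$. We may assume $F>0$. For $\Lambda\geq F$
let $U_\Lambda$ be the union of the open balls $B(y_j,(s_j/\Lambda)^{1/n})$ over all $j$ with
$s_j\geq\Lambda$. We show that for every ball $B$ of radius $r\geq1$
\begin{equation}\label{level}
\|u\|_{L^2(B\setminus U_\Lambda)}\leq Cr^{1/2}\Lambda .
\end{equation}
Since $\|u\|\leq\eps^{-1/2}F$, we may assume $r<1/\eps$.

Put $R_j=(s_j/\Lambda)^{1/(n'-1)}$, and call $j$ strong if $R_j\geq t_*$. Start from the balls
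$B(y_j,R_j)$ with $j$ strong. Whenever two balls $B(p,t)$ and $B(p',t')$ with $t'\leq t$ satisfy
$|p-p'|<t^A$, replace them by $B(p,t^{A+1})$, which contains both. After fewer than $m$ steps we obtain
balls satisfying (\ref{sep}), and each of the original balls lies in one of them. For every $i$ there is a
strong $j$ with $p_i=y_j$ and $t_i^5\leq R_j^{5(A+1)^m}=(s_j/\Lambda)^{1/n}$. Thus
$B(p_i,t_i^5)\subset U_\Lambda$.

Let $\phi$ be a unit vector in $L^2(B\setminus U_\Lambda)$. By (\ref{AH2}) and Step 3 there is $w$ with
$(-\Delta-\kappa^2)w=\phi$ and $\|w\|_*\leq Cr^{1/2}$, and with
$\|w\|_{L^2(B(y_j,R_j))}\leq Cr^{1/2}2^{-R_j}$ for strong $j$. For these $j$,
\[
s_j\|\jp{x-y_j}^{-n'}w\|\leq Cr^{1/2}s_j\big(2^{-R_j}+R_j^{1/2-n'}\big)\leq Cr^{1/2}\Lambda .
\]
For the other $j$ the final bound holds too, because $s_j\leq C\Lambda$.

Choose $0\leq\chi\leq1$ equal to one on the ball of radius $1/\eps$ concentric with $B$ and zero outside
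the ball of twice that radius, with first and second derivatives $O(\eps)$. Then
$(-\Delta-\kappa^2)\chi w=\phi+h$. The bound on $\|w\|_*$ and the interior estimate for $\nabla w$ give
\[
\|\chi w\|\leq Cr^{1/2}\eps^{-1/2},\qquad\|h\|\leq Cr^{1/2}\eps^{1/2}.
\]
Hence every term on the right of
\[
\ip\phi u=\sum_j\ip{\chi w}{S_j}+\ip{\chi w}\eta-\ip hu
\]
is at most $Cr^{1/2}\Lambda$ in modulus. This proves (\ref{level}).

\emph{Step 5: Conclusion.} Put $\sigma(z)=3^n\sum_j\jp{z-y_j}^{-n}s_j$. If $\Lambda\geq\sigma(z)$, the
ball of $U_\Lambda$ with centre $y_j$ has radius between $1$ and $\jp{z-y_j}/3$, so it does not meet
$B(z,1)$. Where $\sigma(z)\geq F$, we use (\ref{level}) with $\Lambda=\sigma(z)$ and get
$[u](z)\leq C\sigma(z)^2$. Where $\sigma(z)<F$, we have $[u](z)=\mu(z)$ with
$\mu=[1_{\R^d\setminus U_F}u]$, and $M(\mu)\leq CF^2$ by (\ref{level}). This is (\ref{bound}).
\hspace*{\fill}$\Box$

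\subsection{Proof of Proposition \ref{limits}}

By (\ref{higher}) and density we may take $g$ to be a Schwartz function. We have to show that
$e^{itK_2}Je^{-itK_1}\Psi$ converges when $(J,K_1,K_2)$ is one of
\[
(a(g),H,H+1),\quad(a^*(g),H,H-1),\quad(1,H,H_V),\quad(1,H_V,H).
\]
The last two cases together give the unitarity of $U_+$. In each case $K_2J-JK_1$ is multiplication by a
function $v(x)$ with $\jp x^2v$ bounded. By density we may assume that $\Psi=1_G(K_1)\Psi$ with
$G=G_p\cap(G_p+1)\cap(G_p-1)$. Then (\ref{kato1}) and (\ref{kato2}) hold on $G$ for both $K_1$ and $K_2$.
Write $\Psi_t=e^{-itK_1}\Psi$ and $Y=1-1_G(K_2)$. By (\ref{kato2}) for $K_2$ and duality,
\[
\Big\|1_G(K_2)\int_s^te^{i\tau K_2}v\Psi_\tau\,d\tau\Big\|^2
\leq C\int_s^t\|\jp x^{-1}\Psi_\tau\|^2\,d\tau .
\]
So $1_G(K_2)e^{itK_2}J\Psi_t$ converges, and it remains to show that $YJ\Psi_t\to0$.

The derivative of $\|J\Psi_t\|^2$ is bounded by $C\|\jp x^{-1}(N+1)^{1/2}\Psi_t\|^2$. This is integrable,
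by (\ref{local}) and by (\ref{kato2}) for $\Psi$ and $K_1\Psi$. Hence $\|J\Psi_t\|^2$ converges, and so
does $\|YJ\Psi_t\|^2$. By Plancherel's theorem, the limit of the latter is
\begin{equation}\label{abel}
\lim_{\eps\to0}\frac\eps\pi\int\|YJ(K_1-z)^{-1}\Psi\|^2\,d\lambda,\qquad z=\lambda+i\eps .
\end{equation}
The region $\lambda\notin G$ does not contribute, because $J1_G(K_1)$ is bounded and $\Psi$ has an
integrable spectral density supported in $G$. On $G$ we use
\[
J(K_1-z)^{-1}\Psi=(K_2-z)^{-1}J\Psi+(K_2-z)^{-1}v(K_1-z)^{-1}\Psi .
\]
As $G$ is closed, $\eps\int_G\|Y(K_2-z)^{-1}\phi\|^2d\lambda\to0$ for every fixed vector $\phi$. This
takes care of the first term. For the second, consider multiplication by
$\eps^{1/2}Y(K_2-z)^{-1}\jp x^{-1}$ in $L^2(G;\cH)$. These operators are uniformly bounded by
(\ref{kato1}). They tend to zero on simple functions, and therefore strongly. Moreover,
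$\jp xv(K_1-z)^{-1}\Psi$ converges in $L^2(\R;\cH)$ as $\eps\to0$, by (\ref{kato2}) and Plancherel's
theorem. So (\ref{abel}) vanishes.
\hspace*{\fill}$\Box$

\end{document}
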